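\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\mi}{\mathbf{i}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Energy cascades and growth of Sobolev norms for the derivative nonlinear Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\textbf{Abstract}: We study the Hamiltonian equation
$$\mi u_t+u_{xx}+\mi\big(f(x,u,\bar u)\big)_x=0,\quad x\in\T:=\R/2\pi\Z,$$
where $f=\partial F/\partial\bar u$ and $F$ is real and vanishes to fourth order at $u=0$. It is integrable for $f=|u|^2u$. Suppose that the coefficient of $u^3$ in $f$ has nonzero average, however small. We prove that for every $s>0$ there are smooth solutions which are arbitrarily small in $H^s$ at time zero and arbitrarily large later, and which carry almost all of their mass to high frequencies. For the equations with cubic part $\mu|u|^2u$ treated by KAM theory, we obtain such growth near certain plane waves for all $s>0$ and, under a mild condition, near the origin for $0<s<1/2$. The proof constructs finite resonant sets in which most modes take part in arbitrarily many resonances, so that the resonant coupling dominates the twist.

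\section{Introduction and Main Results}

We consider the derivative nonlinear Schr\"odinger equation on the circle,
\begin{equation}\label{eq}
\mi u_t+u_{xx}+\mi\big(f(x,u,\bar u)\big)_x=0,\qquad f=\frac{\partial F}{\partial\bar u},\quad x\in\T,
\end{equation}
where $F$ is smooth and real valued. This is the Hamiltonian system
$$u_t=-\frac{d}{dx}\frac{\partial H}{\partial\bar u},\qquad H=-\mi\int_\T u_x\bar u\,dx+\int_\T F(x,u,\bar u)\,dx .$$
The average of $u$ is conserved, and so is the $L^2$ norm when $F$ does not depend on $x$. We write $u=\sum u_je^{\mi jx}$ and $\|u\|_s^2=\sum\max(1,|j|)^{2s}|u_j|^2$. If $F$ vanishes to fourth order at $u=0$, then
\begin{equation}\label{f}
f=\mu(x)|u|^2u+\kappa(x)u^3+3\overline{\kappa(x)}\,u\bar u^2+\kappa'(x)\bar u^3+f_{\geq4}(x,u,\bar u),
\end{equation}
where $\mu$ is real and $f_{\geq4}=O(|u|^4)$.

The choice $f=\mu|u|^2u$, with $\mu\neq0$ constant, gives the integrable derivative Schr\"odinger equation. For analytic perturbations
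\begin{equation}\label{class}
f=\mu|u|^2u+\frac{\partial F_{\geq5}}{\partial\bar u},\qquad F_{\geq5}=O(|u|^5),
\end{equation}
Cantor manifolds of small quasi-periodic solutions were constructed by Liu and Yuan \cite{LY} when $F_{\geq5}$ depends only on $|u|^2$, and by Gao and Liu \cite{GL} in general. These finite dimensional tori do not confine the other solutions. One therefore wants to know whether small solutions of \eqref{eq} stay small, or whether they can send their energy to high frequencies. Our main result is that the second alternative occurs for an open and dense set of nonlinearities \eqref{f}.

\begin{thm}\label{T1}
Let $f$ be as in \eqref{f}, with $\int_\T\kappa\,dx\neq0$. For any $s>0$, $0<\delta<1$ and $K>1$ there exist $T>0$, $L\geq1$ and a smooth solution $u$ of \eqref{eq} on $[0,T]\times\T$, with zero average and with $u(0)$ a trigonometric polynomial, such that:
\begin{itemize}
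\item[(1)] $\|u(0)\|_s\leq\delta$, $\ \|u(T)\|_s\geq K$, and $|u|\leq\delta$ on $[0,T]\times\T$;
\item[(2)] almost all of the mass is transferred:
$$\sum_{L/2\leq|j|\leq2L}|u_j(0)|^2\geq(1-\delta)\|u(0)\|_0^2,\qquad\sum_{|j|\geq KL}|u_j(T)|^2\geq(1-\delta)\|u(0)\|_0^2 .$$
\end{itemize}
\end{thm}

No relation between the sizes of $\kappa$ and $\mu$ is required. Thus the theorem applies to
$$\mi u_t+u_{xx}+\mi\big(|u|^2u+\kappa(u^3+3u\bar u^2)\big)_x=0$$
for every real $\kappa\neq0$, that is, arbitrarily near the integrable equation. The range $s>0$ includes the energy space $H^{1/2}$. It cannot include $s=0$, since this example conserves the $L^2$ norm.

In the class \eqref{class} we have $\kappa=0$, but a term $u^3$ reappears when $f$ is expanded at a nonzero point. Let $F$ be independent of $x$, and let $u_*$ be one of the following solutions:
\begin{itemize}
\item a constant $c\in\C$, in which case we put $l=0$;
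\item if $F$ depends only on $|u|^2$, so that $f=\phi(|u|^2)u$, a plane wave $ce^{\mi(lx-\omega t)}$ with $c>0$, $0\neq l\in\Z$ and $\omega=l^2+l\phi(c^2)$.
\end{itemize}
Set $B=F_{\bar u\bar u}(c)$ and $\sigma=|B|^2+2lB$. The number $B$ is real when $l\ne0$, so $\sigma$ is always real.

\begin{thm}\label{T2}
Assume $F_{uuu\bar u}(c)\neq0$, and let $s>0$, $0<\delta<1$, $K>1$. In each of the following statements $u$ is a smooth solution of \eqref{eq} on some interval $[0,T]$, with the same average as $u_*$ and with $|u|\leq|c|+\delta$.
\begin{itemize}
\item[(1)] If $\sigma=0$ or $s<1/2$, there is $u$ with $\|u(0)-u_*(0)\|_s\leq\delta$ and $\|u(T)\|_s\geq K$.
\item[(2)] For all $\sigma$ and $s$, there is $u$ with $\|u(T)\|_s\geq K\|u(0)\|_s>0$.
\end{itemize}
\end{thm}

\begin{cor}\label{C}
\begin{itemize}
\item[(1)] In \eqref{class}, let $F_{\geq5}$ be real analytic, independent of $x$, and not harmonic. Let $0<\delta<1<K$. For $0<s<1/2$ there is a smooth solution with $\|u(0)\|_s\leq\delta$ and $\|u(T)\|_s\geq K$. For every $s>0$ there is a smooth solution with $|u|\leq\delta$ and $\|u(T)\|_s\geq K\|u(0)\|_s>0$. If $F_{\geq5}$ depends only on $|u|^2$, both can be taken with zero average.
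\item[(2)] For every real $\nu\neq0$, the equation
$$\mi u_t+u_{xx}+\mi\big(|u|^2u+\nu|u|^4u\big)_x=0$$
has a plane wave of zero average for which the conclusion of Theorem \ref{T2}(1) holds for all $s>0$. For small $|\nu|$ one can take $l=-1$ and $c^2=2+O(\nu)$.
\end{itemize}
\end{cor}

\begin{proof}
(1) Since $F_{\geq5}$ is real and not harmonic, it contains a monomial $u^a\bar u^b$ with $a\geq3$ and $b\geq1$. Hence $F_{uuu\bar u}(c)\neq0$ for some arbitrarily small $c$, and Theorem \ref{T2} applies. If $F$ depends only on $|u|^2$, take $c>0$ and $l=1$.

(2) Here $F_{uuu\bar u}(c)=6\nu c^2$ and $B=c^2+2\nu c^4$. Choose $l\neq0$ and $c>0$ with $B=-2l$. Then $\sigma=0$.
\end{proof}

The growth of Sobolev norms as a measure of energy transfer was studied by Bourgain \cite{B96,B00} and Kuksin \cite{K97}. Growth from arbitrarily small to arbitrarily large size was proved by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} for the cubic Schr\"odinger equation on $\T^2$. Time estimates were given in \cite{GK}, growth near plane waves and finite gap tori in \cite{Hani,GHHMP}, and unbounded orbits recently by Chen \cite{Chen1}. The resonances in \cite{CKSTT} are rectangles, and rectangles degenerate in dimension one.

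On the circle, large growth is known for the half-wave equation \cite{GG,Chen2}, and Maspero and Murgante \cite{MM} proved it for a quasi-linear equation with dispersion $|j|^\alpha$, $0<\alpha<1$. Their work is the closest to ours among equations with a derivative in the nonlinearity, but its mechanism needs sublinear dispersion. For the dispersion $j^2$, exchanges of energy between finitely many modes were found in \cite{GT,HT}, and by Takaoka \cite{Tak} for a derivative equation. We know of no earlier result on arbitrarily large growth from small data for \eqref{eq}.

By contrast, the integrable equation is globally well-posed on the circle \cite{BP}, and its small solutions obey a priori bounds in $H^s$ for $0<s<1/2$ \cite{KS}. Corollary \ref{C}(1) shows that these bounds are destroyed by every translation invariant perturbation \eqref{class} that is not harmonic.

We follow the general scheme of \cite{CKSTT}: a finite closed resonant set, a model system, a scaling, and an approximation argument. The resonances come from the term $u^3\bar u$ of $F$, and are the solutions of
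\begin{equation}\label{res}
j_1+j_2+j_3=j_4,\qquad j_1^2+j_2^2+j_3^2=j_4^2 .
\end{equation}
The simplest is $(2,2,-1,3)$. The symplectic structure has opposite signs on positive and negative modes. Because of this, the mode $2j$ can give one quarter of its mass to $-j$ and three quarters to $3j$. Repeating this step produces a multiplicative random walk which drifts to infinity.

The main difficulty is the twist $\mu\sum|u_j|^4$, the term which provides the parameters in KAM theory. When $|\kappa|$ is much smaller than $|\mu|$, it detunes any single resonance before much mass has moved. To overcome it we use $D$ different resonances, all nearly proportional to $(2,2,-1,3)$, and take the modes in the multiplicative group generated by their ratios. Each mode then lies in $4D$ resonances. On slowly varying states the coupling is multiplied by $D$, while the twist is not.

This leaves two arithmetic problems. First, the group must contain no other resonances. This is a unit equation in a function field, which we solve completely. Second, a finite part of the group must be closed under resonances and have a negligible boundary. This is possible because, in suitable coordinates, each resonance consists of alternate vertices of a cube.

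The passage to the partial differential equation uses known ideas: profiles with an extra fast variable \cite{JMR}, averaging by compactness \cite{Sch}, normal forms and modified energies \cite{Sh,HITW}, and the reduction near a plane wave in \cite{FGL,Hani}.

The paper is organized as follows. Section 2 states a cascade theorem for the resonant system. Theorems \ref{T1} and \ref{T2} are deduced from it in Sections 3 and 4. Sections 5--7 prove the cascade theorem: we solve the model system, construct the resonant set, and compare the two dynamics. Section 8 collects standard energy estimates.

We end with what is not proved. We do not obtain an unbounded orbit or an effective bound for $T$. In the class \eqref{class}, Theorem \ref{T2} does not allow $F$ to depend on $x$, and we do not decide whether the origin is stable in $H^s$ for $s\geq1/2$.

\section{A Cascade Theorem}

Let $\bar\Z=\Z\setminus\{0\}$, and let $\mathcal R$ be the set of solutions of \eqref{res} in $\bar\Z^4$. For constants $\mu\in\R$ and $\kappa,\kappa'\in\C$, put
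\begin{equation}\label{f3}
f_3(v)=\mu|v|^2v+\kappa v^3+3\bar\kappa v\bar v^2+\kappa'\bar v^3 .
\end{equation}
We identify a sequence $z=(z_j)_{j\in\bar\Z}$ with the function $\sum z_je^{\mi jy}$. The resonances of $|v|^2v$ are trivial, and $\bar v^3$ has none. Hence
\begin{equation}\label{avg}
\Big(\frac1{2\pi}\int_0^{2\pi}e^{-\mi\tau\partial_y^2}\big(-\partial_yf_3(e^{\mi\tau\partial_y^2}z)\big)d\tau\Big)_j=X_j(z)-2\mi\mu\|z\|_0^2\,jz_j,
\end{equation}
where
$$X_j(z)=-\mi j\Big(-\mu|z_j|^2z_j+\kappa\sum_{(j_1,j_2,j_3,j)\in\mathcal R}z_{j_1}z_{j_2}z_{j_3}+3\bar\kappa\sum_{(j,j_2,j_3,j_4)\in\mathcal R}\bar z_{j_2}\bar z_{j_3}z_{j_4}\Big).$$
We call
\begin{equation}\label{RS}
\frac{dz_j}{d\theta}=X_j(z),\qquad j\in\bar\Z,
\end{equation}
the resonant system. By the first relation in \eqref{res}, its finitely supported solutions conserve $\|z\|_0$. The last term of \eqref{avg} is only a translation: if $z$ solves \eqref{RS} and $b\in\R$, then $\zeta_j=e^{-\mi bj\theta}z_j$ solves $\dot\zeta_j=X_j(\zeta)-\mi bj\zeta_j$.

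\begin{thm}\label{TC}
Let $\mu\in\R$, $\kappa\neq0$, $s>0$, $K>1$ and $0<\eta\leq1/4$. There exist a finite set $\Lambda\subset\bar\Z$, an integer $N_0\geq1$, a time $\Theta>0$ and a solution $z$ of \eqref{RS} on $[0,\Theta]$, supported in $\Lambda$ and with $\|z\|_0=1$, such that
\begin{equation}\label{C1}
\sum_{j\notin[N_0/2,\,2N_0]}\big(1+|j/N_0|^{2s}\big)|z_j(0)|^2\leq\eta,\qquad\sum_{|j|<KN_0}|z_j(\Theta)|^2\leq\eta .
\end{equation}
\end{thm}

In particular,
\begin{equation}\label{C2}
\|z(0)\|_s\leq(4^s+1)^{1/2}N_0^s,\qquad\|z(\Theta)\|_s\geq\tfrac{\sqrt3}2(KN_0)^s .
\end{equation}
In the next two sections we set $\delta_1=\delta/(2^s+1)$ and fix $K_1\geq K$ with $\delta_1K_1^s\geq2K$. We apply Theorem \ref{TC} with $K_1$ in place of $K$ and with $\eta=\delta/4$. After that an integer $N$ tends to infinity. Constants in these sections may depend on $z$, but not on $N$.

\section{Proof of Theorem \ref{T1}}

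Let $\mu_0$ and $\kappa_0\neq0$ be the averages of $\mu$ and $\kappa$. Take $z$ from Theorem \ref{TC} for these constants, and let $\zeta_j=e^{-2\mi\mu_0j\theta}z_j$. Put
$$h=1/N,\qquad\eps=\delta_1(NN_0)^{-s},\qquad\lambda=N/\eps^2,\qquad\cD=\partial_y+h\partial_x .$$
The function $u(t,x)=\eps V(N\eps^2t,x,Nx)$ solves \eqref{eq} whenever $V(\theta,x,y)$ solves, on $\T^2$,
\begin{equation}\label{V}
V_\theta=\mi\lambda\cD^2V-\cD g(x,V),\qquad g(x,V)=\eps^{-3}f(x,\eps V,\eps\bar V).
\end{equation}
Here $g=f_3(x,V)+O(\eps)$ in every $C^m$ norm on bounded sets, where $f_3(x,\cdot)$ is the cubic part of \eqref{f}.

\subsection{An Approximate Solution}

Let $V^0=\sum_{j\in\Lambda}\zeta_j(\theta)e^{\mi(jy-\lambda j^2\theta)}$. Then
\begin{equation}\label{exp}
f_3(x,V^0)=\sum_{j,\omega,p}c_{j\omega p}(\theta)\,e^{\mi(jy+px-\lambda\omega\theta)} .
\end{equation}
The pair $(j,\omega)$ ranges over a finite subset of $\Z^2$. The coefficients do not depend on $N$, and $c_{j\omega p}$ and $\dot c_{j\omega p}$ decay faster than any power of $p$. We split the terms of \eqref{exp} into three groups.

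\emph{Terms with $j\neq0$, $p=0$, $\omega=j^2$.} By \eqref{avg}, applying $-\cD$ to their sum gives exactly $(\partial_\theta-\mi\lambda\cD^2)V^0$.

\emph{Terms with $j=0$ or $|p|>\sqrt N$.} Applying $\cD$ to their sum gives $O(h)$ in every $H^m(\T^2)$.

\emph{The remaining terms.} Put $d=(j+hp)^2-\omega$. If $\omega\neq j^2$, then $|d|\geq1/2$ for large $N$. If $\omega=j^2$, then $p\neq0$ and $|d|=h|p||2j+hp|\geq h$. In both cases $\lambda|d|\geq\eps^{-2}$. Summing over these terms only, define
$$V^1=-\sum\frac{j+hp}{\lambda d}\,c_{j\omega p}(\theta)\,e^{\mi(jy+px-\lambda\omega\theta)} .$$
Then $V^1=O(\eps^2)$ in every $H^m(\T^2)$. Moreover, $(\partial_\theta-\mi\lambda\cD^2)V^1$ equals $-\cD$ applied to the third group, up to $O(\eps^2)$.

It follows that $V^a=V^0+V^1$ is bounded in $H^4(\T^2)$, and that uniformly on $[0,\Theta]$
\begin{equation}\label{resid}
\|V^a_\theta-\mi\lambda\cD^2V^a+\cD g(\cdot,V^a)\|_{H^3(\T^2)}\leq C(\eps+h).
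\end{equation}

\subsection{Using the Cascade Theorem}

Let $V$ be the solution of \eqref{V} with $V(0)=V^0(0)$, given by Lemma \ref{LA}(1). Put $w=V-V^a$, so that $\|w(0)\|_{H^3}\leq C\eps^2$. The operator $\mi\cD^2$ is skew-adjoint on $H^3(\T^2)$. By \eqref{resid} and Lemma \ref{LA}(2), as long as $\|w\|_{H^3}\leq1$,
$$\frac d{d\theta}\|w\|_{H^3}^2\leq C\|w\|_{H^3}^2+C(\eps+h)\|w\|_{H^3}.$$
Gronwall's inequality and the embedding $H^3(\T^2)\subset W^{1,\infty}(\T^2)$ show that, for large $N$, the solution exists on $[0,\Theta]$ and $\sup|V-V^0|\leq C(\eps+h)$.

Set $T=\Theta/(N\eps^2)$ and $L=NN_0$, so that $\eps L^s=\delta_1$. The datum $u(0)=\eps\sum z_j(0)e^{\mi Njx}$ has zero average and $\|u(0)\|_0=\eps$. By \eqref{C2}, $\|u(0)\|_s\leq\delta$. Also $|u|\leq C\eps\leq\delta$ for large $N$.

The function $u(T)/\eps$ differs uniformly by $o(1)$ from a trigonometric polynomial whose coefficient of index $Nj$ has modulus $|z_j(\Theta)|$. Hence \eqref{C1} gives statement (2), and
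$$\|u(T)\|_s\geq\tfrac12\eps(K_1L)^s=\tfrac12\delta_1K_1^s\geq K .$$
This proves Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2}}

Write the Taylor expansion of $f$ at $c$ as
$$f(c+v)=f(c)+Av+B\bar v+f_2(v)+f_3(v)+O(|v|^4).$$
The number $A$ is real, and $f_3$ has the form \eqref{f3} with $\kappa=F_{uuu\bar u}(c)/6\neq0$. If $l\neq0$, then $A=\phi(c^2)+B$. Let $z^*$ denote the solution given by Theorem \ref{TC} for this $f_3$. We keep the notation $h=1/N$, $\lambda=N/\eps^2$, and for now require only that
\begin{equation}\label{regime}
\eps\to0\quad\text{and}\quad\frac{\sigma}{N\eps^2}\to0\qquad\text{as }N\to\infty .
\end{equation}

\subsection{The Reduced Equation}

Denote by $[\,\cdot\,]$ the average in $y$, and let $\Pi=\mathrm{Id}-[\,\cdot\,]$. We take data for which $e^{-\mi lx}u$ is $2\pi/N$-periodic, a property preserved by uniqueness. We also require $u(0)$ to have average $c$ if $l=0$, and $\|u(0)\|_0=c$ if $l\neq0$. Write
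$$u=e^{\mi(lx+\vartheta(t))}W,\qquad W=r+\eps v(\theta,y),\qquad\theta=N\eps^2t,\quad y=N\big(x-(2l+A)t\big),$$
with $[v]=0$. If $l=0$, we take $\vartheta=0$ and $r=c$. If $l\neq0$, we let $\vartheta$ be the argument of $u_l$, and conservation of the $L^2$ norm gives $r=(c^2-\eps^2\|v\|_0^2)^{1/2}$. This is valid as long as $\eps\|v\|_0<c$.

When $l\ne0$, the equation for the average of $W$ gives $\dot\vartheta=-l^2-l\gamma$ with $\gamma=\mathrm{Re}[f(W)]/r$. In both cases the remaining modes satisfy
$$v_\theta=\mi\lambda v_{yy}-\eps^{-3}\partial_y\big(f(W)-\eps Av\big)-\mi lh\eps^{-3}\Pi\big(f(W)-\gamma W\big),$$
where all terms containing $l$ are absent if $l=0$. Put
$$\mathcal G(v)=\eps^{-3}\big(f(r+\eps v)-f(r)-\eps(Av+B\bar v)-\eps^2f_2(v)\big),\qquad\tilde\gamma=\eps^{-2}\big(\gamma-\phi(c^2)\big).$$
Then
\begin{equation}\label{red}
v_\theta=\lambda\mathcal Lv+\eps^{-1}Q(v)+R(v),
\end{equation}
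where
\begin{align*}
\mathcal Lv&=\mi v_{yy}-hB\bar v_y-\mi lh^2B(v+\bar v),\\
Q(v)&=-\partial_yf_2(v)-\mi lh\Pi f_2(v),\\
R(v)&=-\partial_y\mathcal G(v)-\mi lh\Pi\mathcal G(v)+\mi lh\tilde\gamma v .
\end{align*}

Suppose that $\|v\|_2$ is bounded. Then $r-c=\eps^2\varrho(v)+O(\eps^4)$, where $\varrho=0$ if $l=0$ and $\varrho(v)=-\|v\|_0^2/(2c)$ otherwise. Hence $\tilde\gamma$ is bounded. For fixed $r$, the map $\mathcal G$ is a smooth pointwise function of $v$ with symmetric Jacobian and $\mathcal G(0)=0$. By Taylor's formula,
$$\mathcal G(v)=f_3(v)+\varrho\,(A'v+B'\bar v)+O(\eps)$$
in every $C^m$ norm on bounded sets, with constants $A'\in\R$ and $B'\in\C$. We set
$$R_0(v)=-\partial_y\big(f_3(v)+\varrho(v)(A'v+B'\bar v)\big).$$

Next we diagonalize $\mathcal L$. Write $v_j^+=v_j$ and $v_j^-=\overline{v_{-j}}$. On the pair $(v_j^+,v_j^-)$, the operator $\mathcal L$ acts as the matrix
$$-\mi\begin{pmatrix}j^2+lh^2B&hB(j+lh)\\h\bar B(j-lh)&-j^2-lh^2B\end{pmatrix}.$$
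Since $lB$ is real, its eigenvalues are $\mp\mi\Omega_j$, where
$$\Omega_j=(j^4+h^2\sigma j^2)^{1/2}=j^2+O(h^2|\sigma|).$$
Define a real-linear operator $S$ by
$$(Sz)_j=z_j+\beta_jz_j^-,\qquad\beta_j=-\frac{hB(j+lh)}{j^2+lh^2B+\Omega_j}.$$
The vectors $(1,\overline{\beta_{-j}})$ and $(\beta_j,1)$ are eigenvectors of the above matrix. Thus $S^{-1}\mathcal LS$ is multiplication by $-\mi\Omega_j$. Since $|\beta_j|\leq Ch/|j|$, the operators $S^{\pm1}-\mathrm{Id}$ map $H^{m}$ to $H^{m+1}$ with norm $O(h)$.

In the variable $z=S^{-1}v$, equation \eqref{red} becomes
\begin{equation}\label{z}
z_\theta=\mi\lambda z_{yy}+\eps^{-1}\tilde Q(z)+\tilde R(z).
\end{equation}
Here $\tilde Q(z)=S^{-1}Q(Sz)$, and $\tilde R(z)$ is $S^{-1}R(Sz)$ plus the Fourier multiplier $-\mi\lambda(\Omega_j-j^2)$ applied to $z$. By \eqref{regime}, this multiplier tends to zero uniformly in $j$.

Let $\langle\cdot,\cdot\rangle_m$ be the real scalar product of $H^m$. On any ball $\|z\|_2\leq K_0$ we have
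\begin{equation}\label{bds}
\begin{gathered}
\|\tilde Q(z)\|_{m-1}+\|\tilde R(z)\|_{m-1}\leq C\|z\|_m\quad(m=2,4),\\
|\langle\tilde R(z),z\rangle_4|\leq C\|z\|_4^2,\qquad\|\tilde R(z)-R_0(z)\|_1=o(1).
\end{gathered}
\end{equation}
These follow from Lemma \ref{LA}(3) and the expansion of $\mathcal G$. For the second line, note that $\langle S^{-1}R(v),S^{-1}v\rangle_4$ differs from $\langle R(v),v\rangle_4$ by at most $Ch\|R(v)\|_3\|v\|_4$.

\subsection{A Modified Energy}

For nonzero integers with $j_1+j_2+j_3=0$, let $j_{\max}$ and $j_{\min}$ be the largest and smallest of their moduli. Two of the three moduli are at least $j_{\max}/2$. For any signs $a_1,a_2,a_3$,
\begin{equation}\label{div}
\Delta:=a_1j_1^2+a_2j_2^2+a_3j_3^2\quad\text{satisfies}\quad|\Delta|\geq j_{\max}j_{\min}.
\end{equation}
This is clear if the signs agree. Otherwise it follows from $j_1^2+j_2^2-j_3^2=-2j_1j_2$.

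We claim that
$$\langle\tilde Q(z),z\rangle_4=\sum_{a}\sum_{j_1+j_2+j_3=0}k^a_{j_1j_2j_3}z_{j_1}^{a_1}z_{j_2}^{a_2}z_{j_3}^{a_3},\qquad|k^a_{j_1j_2j_3}|\leq Cj_{\max}^8\,j_{\min}.$$
Indeed, $f_2$ is the gradient of a real cubic form. After symmetrization, the coefficients of $\langle\partial_yf_2(v),v\rangle_4$ are therefore constant multiples of $j_1^9+j_2^9+j_3^9$, which is $O(j_{\max}^8j_{\min})$. The substitution $v=Sz$ preserves this bound. All other terms contain $lh\Pi f_2$ or a factor $S^{-1}-\mathrm{Id}$, and have coefficients $O(hj_{\max}^8)$.

Let $\mathcal K(z)$ be the real part of the same sum with $k$ replaced by $k/(\mi\Delta)$. By \eqref{div}, its coefficients are $O(j_{\max}^7)$. Young's inequality gives
$$|\mathcal K(z)|\leq C\|z\|_4^2\|z\|_1,\qquad|d\mathcal K(z)w|\leq C\big(\|z\|_4\|z\|_1\|w\|_3+\|z\|_4^2\|w\|_1\big).$$
By construction, $d\mathcal K(z)(\mi z_{yy})=-\langle\tilde Q(z),z\rangle_4$. Hence $E=\frac12\|z\|_4^2+h\eps\mathcal K(z)$ satisfies, along \eqref{z},
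$$\frac{dE}{d\theta}=\langle\tilde R(z),z\rangle_4+h\,d\mathcal K(z)\big(\tilde Q(z)+\eps\tilde R(z)\big).$$
As long as $\|z\|_2\leq K_0$, the right side is at most $C\|z\|_4^2$ by \eqref{bds}, and $E$ is comparable to $\|z\|_4^2$ for large $N$. On such a time interval,
\begin{equation}\label{H4}
\|z(\theta)\|_4\leq Ce^{C\theta}\|z(0)\|_4 .
\end{equation}

\subsection{Passing to the Limit}

Take $z(0)=z^*(0)$, $\vartheta(0)=0$ and $K_0=1+\max_{[0,\Theta]}\|z^*\|_2$. Let $[0,\theta_N]$ be the largest interval in $[0,\Theta]$ on which the solution exists and $\|z\|_2\leq K_0$. By Lemma \ref{LA}(1), either $\theta_N=\Theta$ or $\|z(\theta_N)\|_2=K_0$.

We have $\tilde Q(z)_j=\sum q\,z_{j_1}^{a_1}z_{j_2}^{a_2}$, summed over signs and over $j_1+j_2=j$, with coefficients $|q|\leq C|j|$. Define $\mathcal B(z)$ by dividing each coefficient by $\mi(a_1j_1^2+a_2j_2^2-j^2)$. By \eqref{div}, $\mathcal B$ has bounded coefficients, so it is a bounded quadratic map on $H^m$ for $m\geq1$. The function $w=e^{-\mi\lambda\theta\partial_y^2}\big(z+h\eps\mathcal B(z)\big)$ satisfies
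$$w_\theta=e^{-\mi\lambda\theta\partial_y^2}\Big(\tilde R(z)+h\,d\mathcal B(z)\big(\tilde Q(z)+\eps\tilde R(z)\big)\Big).$$
By \eqref{bds} and \eqref{H4}, on $[0,\theta_N]$ the function $w$ is bounded in $H^4$, its derivative is bounded in $H^3$, and
$$w_\theta=\mathcal F(\lambda\theta,w)+o(1)\ \text{ in }H^1,\qquad\mathcal F(\tau,w):=e^{-\mi\tau\partial_y^2}R_0(e^{\mi\tau\partial_y^2}w).$$

Extend $w$ as a constant after $\theta_N$. By the Arzel\`a--Ascoli theorem, every sequence $N\to\infty$ has a subsequence along which $\theta_N\to\theta_\infty$ and $w\to w_\infty$ in $C([0,\Theta],H^2)$. The map $\mathcal F:\T\times H^2\to H^1$ is continuous, and $\lambda\to\infty$. Approximating $w_\infty$ by step functions, we find that on $[0,\theta_\infty]$
\begin{equation}\label{lim}
\dot w_\infty=\frac1{2\pi}\int_0^{2\pi}\mathcal F(\tau,w_\infty)\,d\tau,\qquad w_\infty(0)=z^*(0).
\end{equation}

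The term with $B'$ has zero average in $\tau$. So, by \eqref{avg}, one solution of \eqref{lim} is $\zeta_j=e^{-\mi bj\theta}z_j^*$ with $b=2\mu+A'\varrho(z^*(0))$. It is the only one in $C([0,\theta_\infty],H^2)$. Indeed, Lemma \ref{LA}(3) and the Lipschitz continuity of $\varrho$ on balls of $L^2$ give
$$\langle R_0(v)-R_0(v'),v-v'\rangle_0\leq C\|v-v'\|_0^2$$
on balls of $H^2$, and this inequality survives the averaging.

Thus $w_\infty=\zeta$ on $[0,\theta_\infty]$, and $\|z(\theta_N)\|_2\to\|\zeta(\theta_\infty)\|_2<K_0$. We conclude that $\theta_N=\Theta$ for all large $N$, and that $|v_j(\Theta)|\to|z_j^*(\Theta)|$ for every $j$.

Let $T=\Theta/(N\eps^2)$. For $j\neq0$ we have $|u_{l+Nj}|=\eps|v_j|$. By \eqref{C2},
$$\|u(0)-u_*(0)\|_s\leq\eps(NN_0)^s\big((4^s+1)^{1/2}+o(1)\big),\qquad\|u(T)\|_s\geq\tfrac12\eps(K_1NN_0)^s .$$
Also $|u|\leq|c|+C\eps$, and $u$ has the same average as $u_*$ once $N>|l|$.

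For statement (1), take $\eps=\delta_1(NN_0)^{-s}$. Then \eqref{regime} holds if $\sigma=0$ or $s<1/2$, and the two inequalities give the claim.

For statement (2), take $\eps=N^{-s_0}$ with $0<s_0<\min(s,1/2)$. Then \eqref{regime} holds and $\eps N^s\to\infty$. Hence $\|u(0)\|_s\leq(2^s+1)\eps(NN_0)^s$ for large $N$, and the claim follows from the choice of $K_1$. \qed

\section{The Model System}

Sections 5--7 prove Theorem \ref{TC}. For $k\geq0$ let
$$\Delta_k=\{(m,n)\in\Z^2:m,n\geq0,\ m+n\leq k\},\qquad r_{mn}=(1/2)^m(3/2)^n .$$
We call $m+n$ the level of $(m,n)$. The model system has real unknowns $Z_{mn}$, which are zero outside $\Delta_k$:
\begin{equation}\label{toy}
\begin{gathered}
\dot Z_{mn}=r_{mn}P_{mn}(Z),\\
P_{mn}(Z)=-2Z_{mn}Z_{m+1,n}Z_{m,n+1}+Z_{m-1,n}^2Z_{m-1,n+1}+Z_{m,n-1}^2Z_{m+1,n-1}.
\end{gathered}
\end{equation}
Nonnegative data give nonnegative solutions for $\theta\geq0$, because each equation is linear in its own unknown and has a nonnegative source. With $\Phi_{mn}=4r_{mn}Z_{mn}^2Z_{m+1,n}Z_{m,n+1}\geq0$,
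\begin{equation}\label{flux}
\frac d{d\theta}Z_{mn}^2=-\Phi_{mn}+\frac14\Phi_{m-1,n}+\frac34\Phi_{m,n-1}.
\end{equation}
So $\sum Z_{mn}^2$ is conserved, solutions are global, and mass moves only to higher levels.

\begin{lem}\label{Ltoy}
Given $K>1$ and $0<\eta<1$, there is $k\geq1$ with the following property. For every $\epsilon>0$ there exist $\Theta>0$ and a nonnegative solution of \eqref{toy} on $\Delta_k$ such that
\begin{equation}\label{seed}
Z_{00}(0)=1,\qquad Z_{mn}(0)\leq\epsilon\ \text{ for }(m,n)\neq(0,0),
\end{equation}
$\sum Z_{mn}^2\leq2$, and $\sum_{r_{mn}<K}Z_{mn}(\Theta)^2\leq\eta$.
\end{lem}

\begin{proof}
Let $M_i$ be the sum of $Z_{mn}^2$ over level $i$. We first prove, by induction on $k$, that for all $\epsilon,\eta'>0$ there are a solution on $\Delta_k$ satisfying \eqref{seed} and a time $\Theta>0$ at which $\sum_{i<k}M_i<\eta'$. For $k=0$ there is nothing to prove.

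Take a solution on $\Delta_{k-1}$ with $\sum_{i<k-1}M_i<\eta'/2$ at a time $\Theta'$. Extended by zero, it solves the system on $\Delta_k$. Change its initial values on level $k$ to a small $\epsilon'\in(0,\epsilon]$. By continuity the inequality at time $\Theta'$ persists, and by \eqref{flux} it holds at all later times. The unknowns on level $k$ are nondecreasing, so they stay at least $\epsilon'$. Therefore
$$\dot M_k=\sum_{m+n=k-1}\Phi_{mn}\geq cM_{k-1}$$
for some $c>0$. Since $M_k$ is bounded, $M_{k-1}$ is integrable on $[0,\infty)$. So $M_{k-1}(\Theta)<\eta'/2$ for some $\Theta\geq\Theta'$, which completes the induction.

Now consider the random walk with steps $(1,0)$ and $(0,1)$, of probabilities $1/4$ and $3/4$. Let $p_{mn}$ be the probability that, started at $(m,n)\in\Delta_k$, it reaches level $k$ at a point where $r<K$. Below level $k$ we have $p_{mn}=\frac14p_{m+1,n}+\frac34p_{m,n+1}$. By \eqref{flux}, $\sum p_{mn}Z_{mn}^2$ is conserved. Hence the mass at the points of level $k$ with $r_{mn}<K$ never exceeds $p_{00}+(k+1)^2\epsilon^2$.

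The mean increment of $\log r$ in one step is
$$\tfrac14\log\tfrac12+\tfrac34\log\tfrac32=\tfrac14\log\tfrac{27}{16}>0 .$$
By the law of large numbers, $p_{00}\leq\eta/3$ for large $k$. Fix such a $k$, decrease $\epsilon$ so that $(k+1)^2\epsilon^2\leq\eta/3$, and apply the first part with $\eta'=\eta/3$.
\end{proof}

\section{The Resonant Set}

Fix an integer $D\geq1$. Let $G\cong\Z^{3D}$ be the free abelian group with basis $a_\tau,b_\tau,c_\tau$, $1\leq\tau\leq D$. Define a homomorphism $J$ from $G$ to the multiplicative group of the field $\Q(\xi_1,\dots,\xi_D)$ by
$$J(a_\tau)=\xi_\tau,\qquad J(b_\tau)=-\frac{\xi_\tau}{1+\xi_\tau},\qquad J(c_\tau)=\frac{1+\xi_\tau+\xi_\tau^2}{1+\xi_\tau}.$$
Its image $\mathbb G$ is freely generated by the irreducible polynomials
\begin{equation}\label{gen}
\xi_\tau,\qquad-(1+\xi_\tau),\qquad-(1+\xi_\tau+\xi_\tau^2)\qquad(1\leq\tau\leq D).
\end{equation}
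So $J$ is injective, and $1$ is the only constant in $\mathbb G$.

For nonzero entries, \eqref{res} is equivalent to
$$\frac1{j_1}+\frac1{j_2}+\frac1{j_3}=0,\qquad j_4=j_1+j_2+j_3 .$$
Hence $J$ maps every \emph{basic quadruple}
\begin{equation}\label{basic}
(g,\ g+a_\tau,\ g+b_\tau,\ g+c_\tau),\qquad g\in G,\quad1\leq\tau\leq D,
\end{equation}
to a solution of \eqref{res}.

\subsection{There Are No Other Resonances}

\begin{lem}\label{Lunit}
Let $j_1,\dots,j_4$ be nonzero elements of $\Q(\xi_1,\dots,\xi_D)$ satisfying \eqref{res}, and suppose that at least three of the four entries lie in $\mathbb G$. Then, after a permutation of $j_1,j_2,j_3$, the quadruple is the image of a basic quadruple.
\end{lem}

\begin{proof}
Write $(1/j_1:1/j_2:1/j_3)=(P_1:P_2:P_3)$ with polynomials having no common factor. Their sum is zero, so they are pairwise coprime. The polynomial
$$E=\tfrac12(P_1^2+P_2^2+P_3^2)=P_1^2+P_1P_2+P_2^2$$
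is coprime to each $P_i$, and
\begin{equation}\label{param}
(j_1:j_2:j_3:j_4)=(P_2P_3:P_3P_1:P_1P_2:-E).
\end{equation}

Call a polynomial admissible if it is a nonzero constant times a product of the polynomials \eqref{gen}. We may assume $j_1,j_2\in\mathbb G$, and then $P_1$ and $P_2$ are admissible. If $j_3\in\mathbb G$, then $P_3$ is admissible. If $j_4\in\mathbb G$, then $E/(P_2P_3)=-j_4/j_1$ is in lowest terms, so $P_3$ and $E$ are both admissible.

The $P_i$ are not all constant. Otherwise the three entries in $\mathbb G$ would have constant ratios and would be equal, which \eqref{res} does not allow.

Next, the $P_i$ depend on a single variable. By symmetry, suppose that $P_3$ is divisible by one of the polynomials \eqref{gen} in $\xi_\tau$, and let $\xi^*$ be a complex root of that polynomial. For $i=1,2$ write $P_i=A_i(\xi_\tau)B_i$, where $B_i$ does not involve $\xi_\tau$. Coprimality gives $A_i(\xi^*)\neq0$, and
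$$A_1(\xi^*)B_1+A_2(\xi^*)B_2=0 .$$
Thus $B_1$ and $B_2$ are proportional and coprime, hence constant. So all $P_i$ are polynomials in $\xi:=\xi_\tau$.

\emph{Case 1: $j_4\in\mathbb G$.} The admissible polynomial $E$ is nonconstant and has no real root, so it is divisible by $1+\xi+\xi^2$. Hence the $P_i$ involve only the factors $\xi$ and $1+\xi$. At least two of them are nonconstant. In some order they are therefore $e_1$, $e_2\xi^d$ and $e_3(1+\xi)^{d'}$, with nonzero constants $e_i$ and $d,d'\geq1$. Their sum is zero, and differentiating it gives $d=d'=1$. So they are proportional to $1,\ \xi,\ -1-\xi$.

\emph{Case 2: $j_1,j_2,j_3\in\mathbb G$.} At $\xi=1$ the generators \eqref{gen} take the values $1,-2,-3$. Thus the numbers $P_i(1)$ are proportional to three pairwise coprime integers of the form $(-2)^\alpha(-3)^\beta$, $\alpha,\beta\geq0$, with sum zero.

Exactly one of these integers is even. The other two are powers of $-3$, so they are $1$ modulo $4$, and the even one must be $-2(-3)^\beta$. If $\beta\geq1$, both odd ones equal $1$ and the sum is not zero. So the even one is $-2$. One of the odd ones equals $1$ by coprimality, and then so does the other.

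After a permutation, $P_2/P_1$ is therefore an element of $\mathbb G$ that depends only on $\xi$ and equals $1$ at $\xi=1$. Such an element is a power $\xi^d$. We have $d\neq0$ because the $P_i$ are not all constant, and we may assume $d\geq1$. Then $P_3$ is proportional to $1+\xi^d$. The roots of this polynomial are simple, and none is zero or a cube root of unity. Admissibility forces $d=1$.

In both cases, after a permutation, $(P_1:P_2:P_3)=(\xi:1:-1-\xi)$. By \eqref{param}, the quadruple is $j_1\big(1,J(a_\tau),J(b_\tau),J(c_\tau)\big)$. One of its entries lies in $\mathbb G$, so $j_1\in\mathbb G$.
\end{proof}

\subsection{Closed Boxes}

For $g=\sum_\tau(\alpha_\tau a_\tau+\beta_\tau b_\tau+\gamma_\tau c_\tau)$, define
$$m(g)=\sum_\tau\beta_\tau,\qquad n(g)=\sum_\tau\gamma_\tau,\qquad|g|=\max_\tau\max\big\{|\alpha_\tau+\beta_\tau|,\,|\beta_\tau+\gamma_\tau|,\,|\alpha_\tau+\gamma_\tau|\big\}.$$
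The last expression is a norm, and all basis vectors have norm $1$. We call $(m(g),n(g))$ the type of $g$. At $\xi=(1,\dots,1)$ we have $J(g)=(-1)^{m(g)}r_{m(g)n(g)}$. For $k,R\geq1$, let
$$\Gamma=\{g\in G:\ |g|\leq R,\ (m(g),n(g))\in\Delta_k\}.$$

\begin{lem}\label{Lbox}
If three points of a basic quadruple lie in $\Gamma$, so does the fourth.
\end{lem}

\begin{proof}
On the quadruple \eqref{basic}, the linear forms that define $\Gamma$ exceed their values at $g$ by the following amounts:
$$\begin{array}{llll}
\alpha_\tau+\beta_\tau:&(0,1,1,0),\qquad\quad&m+n:&(0,0,1,1),\\
\beta_\tau+\gamma_\tau:&(0,0,1,1),&m:&(0,0,1,0),\\
\alpha_\tau+\gamma_\tau:&(0,1,0,1),&n:&(0,0,0,1).
\end{array}$$
The forms belonging to other indices are constant on the quadruple. Each form attains its minimum at least twice. Each form other than $m$ and $n$ also attains its maximum at least twice, and $m,n$ are subject only to lower bounds. So any defining inequality of $\Gamma$ that holds at three of the points holds at the fourth.
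\end{proof}

\begin{lem}\label{Lset}
There are points $\xi\in\Q^D$, arbitrarily close to $(1,\dots,1)$, with the following property. Let $N_0\geq1$ be a common denominator of the numbers $J(g)(\xi)$, $g\in\Gamma$. Put $j(g)=N_0J(g)(\xi)$ and $\Lambda=j(\Gamma)$. Then $j$ is injective on $\Gamma$. Moreover, every element of $\mathcal R$ with at least three entries in $\Lambda$ is, up to a permutation of its first three entries, the image of a basic quadruple contained in $\Gamma$.
\end{lem}

\begin{proof}
Choose three of the four positions in \eqref{res}, and fill them with elements of $J(\Gamma)$, repetitions being allowed. The linear equation determines the remaining entry as a rational function of $\xi$. The quadratic equation then takes the form $\psi(\xi)=0$ for a rational function $\psi$. There are finitely many such $\psi$.

Take a rational point $\xi$ near $(1,\dots,1)$ which avoids the zeros of every $\psi\not\equiv0$, and of every $J(g)-J(g')$ with $g\neq g'$ in $\Gamma$. Then $j$ is injective on $\Gamma$. An element of $\mathcal R$ with three entries in $\Lambda$ is $N_0$ times the value at $\xi$ of a solution of \eqref{res} in nonzero rational functions, with three entries in $J(\Gamma)$. Lemmas \ref{Lunit} and \ref{Lbox} finish the proof.
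\end{proof}

\section{Proof of the Cascade Theorem}

\subsection{Choice of the Parameters}

Take $k$ from Lemma \ref{Ltoy}, applied with $K+1$ and $\eta/4$. Choose $\epsilon>0$ so that
\begin{equation}\label{epsch}
2(k+1)^2\Big(1+\big(2(3/2)^k\big)^{2s}\Big)\epsilon^2\leq\eta ,
\end{equation}
and let $Z$ and $\Theta$ be the solution and the time given by that lemma. In this section, constants $C$ depend only on $k$, $\Theta$ and $\mu/|\kappa|$. In particular they do not depend on $D\geq2$, which will be chosen large.

Let $G_0\subset G$ be the subgroup of elements of type $(0,0)$, and put
$$g^0=g-m(g)b_1-n(g)c_1\in G_0 .$$
The map $g\mapsto(g^0,m(g),n(g))$ is a bijection from $G$ to $G_0\times\Z^2$. If $g$ and $g'$ belong to the same basic quadruple, then $|g^0-g'^0|\leq4$.

The number of points of $G_0$ of norm at most $\rho$ is asymptotic to a positive constant times $\rho^{3D-2}$. Given $D$, we can therefore choose $R_0$ so large that
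\begin{equation}\label{folner}
\mathcal N_+:=\#\{g\in G_0:|g|\leq R_0+D+4\}\leq\Big(1+\frac1D\Big)\mathcal N,\qquad\mathcal N:=\#\{g\in G_0:|g|\leq R_0\}.
\end{equation}
Define $\Gamma$ with $R=R_0+D+k$. Finally, take $\xi$, $N_0$ and $\Lambda$ from Lemma \ref{Lset}, with $\xi$ so close to $(1,\dots,1)$ that
\begin{equation}\label{rho}
J(g)(\xi)=(-1)^{m(g)}\rho_g,\qquad\rho_g>0,\qquad|\rho_g-r_{m(g)n(g)}|\leq1/D\qquad(g\in\Gamma).
\end{equation}

\subsection{The Resonant System on $\Lambda$}

By Lemma \ref{Lset}, $X_j(z)=0$ for $j\notin\Lambda$ whenever $z$ is supported in $\Lambda$. So \eqref{RS} restricts to an ordinary differential equation on $\C^\Lambda$.

Multiplying $z$ by a constant phase $e^{\mi\alpha}$ changes $\kappa$ by the factor $e^{\pm2\mi\alpha}$, so we may assume $\kappa=\mi|\kappa|$. Each basic quadruple in $\Gamma$ gives six elements of $\mathcal R$, and different basic quadruples give different ones. If its image is $(j_1,j_2,j_3,j_4)$, it contributes
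$$6|\kappa|j_4\,z_{j_1}z_{j_2}z_{j_3}\ \text{ to }\dot z_{j_4},\qquad-6|\kappa|j_1\,\bar z_{j_2}\bar z_{j_3}z_{j_4}\ \text{ to }\dot z_{j_1},$$
and terms like the second to $\dot z_{j_2}$ and $\dot z_{j_3}$.

Let $e_m=(-1)^{m(m-1)/2}$, so that $e_me_{m+1}=(-1)^m$. Substitute
$$z_{j(g)}(\theta)=e_{m(g)}\,w_g\big(6|\kappa|DN_0\theta\big),$$
and set $w_g=0$ for $g\notin\Gamma$. On the quadruple \eqref{basic} the product of the four signs $e_m$ is $(-1)^{m(g)}$. This is the sign of $j_1$, $j_2$ and $j_4$, and it is opposite to the sign of $j_3$. We obtain $\dot w_g=Y_g(w)$ for $g\in\Gamma$, where
\begin{align*}
Y_g(w)=\frac{\rho_g}D\sum_{\tau=1}^D\Big(&-\bar w_{g+a_\tau}\bar w_{g+b_\tau}w_{g+c_\tau}-\bar w_{g-a_\tau}\bar w_{g-a_\tau+b_\tau}w_{g-a_\tau+c_\tau}\\
&+\bar w_{g-b_\tau}\bar w_{g-b_\tau+a_\tau}w_{g-b_\tau+c_\tau}+w_{g-c_\tau}w_{g-c_\tau+a_\tau}w_{g-c_\tau+b_\tau}\Big)\\
&\hspace{-4em}+\frac{\mi(-1)^{m(g)}\mu\rho_g}{6|\kappa|D}|w_g|^2w_g .
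\end{align*}
The twist now carries a factor $1/D$. If each $w_{g'}$ in the bracket is replaced by $Z_{m(g')n(g')}$, the bracket becomes exactly $P_{m(g)n(g)}(Z)$.

The sum over $\tau$ is an average of products of translates of $w$. Therefore, whenever $\|w\|_{\ell^\infty},\|w'\|_{\ell^\infty}\leq3$,
\begin{equation}\label{lip}
\|Y(w)-Y(w')\|_{\ell^p(\Gamma)}\leq C\|w-w'\|_{\ell^p(\Gamma)},\qquad p=2,\infty .
\end{equation}

\subsection{Comparison with the Model System}

Let $\chi$ be the continuous function on $[0,\infty)$ that equals $1$ on $[0,R_0]$, vanishes on $[R_0+D,\infty)$, and is affine in between. Put $\chi_g=\chi(|g^0|)$ and
$$W_g(\theta)=\chi_g\,Z_{m(g)n(g)}(\chi_g^2\theta),\qquad0\leq\theta\leq\Theta .$$
Then $W$ is supported in $\Gamma$, and $|W_g|\leq\sqrt2$. By homogeneity, for $g\in\Gamma$ of type $(m,n)$,
$$\dot W_g=r_{mn}P_{mn}\big(\chi_gZ(\chi_g^2\theta)\big).$$

If $g'$ lies in a basic quadruple with $g$, then $|\chi_{g'}-\chi_g|\leq4/D$. The maps $\chi\mapsto\chi Z_{mn}(\chi^2\theta)$ are Lipschitz on $[0,1]$ with constant $C$. Hence
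$$\big|W_{g'}-\chi_gZ_{m(g')n(g')}(\chi_g^2\theta)\big|\leq C/D .$$
Together with \eqref{rho}, this gives $|\dot W_g-Y_g(W)|\leq C/D$. The left side vanishes when $|g^0|>R_0+D+4$. By \eqref{folner},
$$\|\dot W-Y(W)\|_{\ell^\infty(\Gamma)}\leq C/D,\qquad\|\dot W-Y(W)\|_{\ell^2(\Gamma)}\leq C\sqrt{\mathcal N}/D .$$

Let $w$ solve $\dot w=Y(w)$ with $w(0)=W(0)$. By \eqref{lip} with $p=\infty$ and Gronwall's inequality, $\|w-W\|_{\ell^\infty}\leq C/D$ for as long as $\|w\|_{\ell^\infty}\leq3$. For large $D$ this holds on all of $[0,\Theta]$. Then \eqref{lip} with $p=2$ gives
\begin{equation}\label{l2}
\|w(\Theta)-W(\Theta)\|_{\ell^2}\leq C\sqrt{\mathcal N}/D .
\end{equation}

We now check \eqref{C1}. The total mass $M=\|w(0)\|_{\ell^2}^2$ is at least $\mathcal N$. Points of type $(0,0)$ have $j(g)\in[N_0/2,2N_0]$. At all other points $|w_g(0)|\leq\epsilon$, and at most $2\mathcal N(k+1)^2$ of them carry a nonzero value. By \eqref{epsch},
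$$\sum_{g\in\Gamma\setminus G_0}(1+\rho_g^{2s})|w_g(0)|^2\leq\eta\mathcal N .$$

If $\rho_g<K$, then $r_{m(g)n(g)}<K+1$. At time $\Theta$, each value of $g^0$ with $|g^0|\leq R_0$ therefore contributes at most $\eta/4$ to $\sum_{\rho_g<K}|W_g|^2$, by Lemma \ref{Ltoy}. There are at most $\mathcal N/D$ other values of $g^0$ in the support of $W$, and each contributes at most $2$. With \eqref{l2} we get, for large $D$,
$$\Big(\sum_{\rho_g<K}|w_g(\Theta)|^2\Big)^{1/2}\leq\sqrt{\mathcal N}\Big(\sqrt{\frac\eta4+\frac2D}+\frac CD\Big)\leq\sqrt{\eta\mathcal N}.$$

Return to $z$, and replace it by $M^{-1/2}z(\theta/M)$. This is again a solution of \eqref{RS}, and it has norm $1$. Since $|j(g)|=N_0\rho_g$, the last two estimates give \eqref{C1}, with $M\Theta/(6|\kappa|DN_0)$ as the final time. Theorem \ref{TC} is proved. \qed

\section{Appendix}

Let $\cD$ be $\partial_y$ on $\T$, or $\partial_y+h\partial_x$ on $\T^2$ with $0\leq h\leq1$. Let $g(\cdot,v)$ be a smooth function of the space variables and of $v\in\C\cong\R^2$, whose Jacobian $g'$ in $v$ is a symmetric matrix. This holds for $g=\partial F/\partial\bar v$ with $F$ real. The constants below depend only on $K_0$, on the Sobolev index, and on finitely many derivatives of $g$ on a bounded set.

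\begin{lem}\label{LA}
\begin{itemize}
\item[(1)] For $\lambda\in\R$ and smooth data, the equation $V_\theta=\mi\lambda\cD^2V-\cD g(\cdot,V)$ has a unique local smooth solution. It can be continued as long as it stays bounded in $W^{1,\infty}$.
\item[(2)] On $\T^2$, if $\|V\|_{H^4}\leq K_0$ and $\|w\|_{H^3}\leq1$, then
$$\big|\big\langle\cD\big(g(\cdot,V+w)-g(\cdot,V)\big),w\big\rangle_{H^3}\big|\leq C\|w\|_{H^3}^2 .$$
\item[(3)] On $\T$, suppose that $g$ depends only on $v$ and that $g(0)=0$. If $v,v'$ have zero average and $\|v\|_2,\|v'\|_2\leq K_0$, then for integers $m\geq1$
$$\|g(v)\|_m\leq C\|v\|_m,\qquad|\langle\partial_yg(v),v\rangle_m|\leq C\|v\|_m^2,$$
$$|\langle\partial_y(g(v)-g(v')),v-v'\rangle_0|\leq C\|v-v'\|_0^2 .$$
\end{itemize}
\end{lem}

\begin{proof}
For a symmetric matrix function $\mathsf S$, integration by parts gives
\begin{equation}\label{ibp}
\langle\mathsf S\cD w,w\rangle_{L^2}=-\tfrac12\langle(\cD\mathsf S)w,w\rangle_{L^2}.
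\end{equation}
We also use Moser's composition estimate, which is the first inequality in (3), and the commutator estimate \cite[Proposition 2.1]{Majda}
\begin{equation}\label{comm}
\|[\partial^\alpha,\mathsf S]w\|_{L^2}\leq C\big(\|\nabla\mathsf S\|_{L^\infty}\|w\|_{H^{m-1}}+\|\nabla^m\mathsf S\|_{L^2}\|w\|_{L^\infty}\big),\qquad|\alpha|=m .
\end{equation}

For (2), write $U=V+w$. Then $\cD\big(g(\cdot,U)-g(\cdot,V)\big)$ equals
$$g'(\cdot,U)\cD w+\big(g'(\cdot,U)-g'(\cdot,V)\big)\cD V+(\cD g)(\cdot,U)-(\cD g)(\cdot,V),$$
where $\cD g$ is the derivative in the space variables at fixed $v$. The first term is handled by \eqref{ibp} and \eqref{comm}. The sum of the others is bounded in $H^3$ by $C\|w\|_{H^3}$.

In (3), the second inequality follows in the same way from $\partial_yg(v)=g'(v)v_y$. For the third, write $g(v)-g(v')=\mathsf S(v-v')$ with $\mathsf S=\int_0^1g'(v'+t(v-v'))\,dt$, and use \eqref{ibp}.

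For $\lambda=0$, statement (1) is the local existence and continuation theorem for symmetric hyperbolic systems \cite[Theorems 2.1 and 2.2]{Majda}. Its proof by energy estimates applies for every $\lambda$, because $\mi\lambda\cD^2$ is skew-adjoint and commutes with derivatives and mollifiers.
\end{proof}

\end{document}
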